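\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lk}{\mathrm{lk}}
\newenvironment{proof}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Analytic non-integrability of the planar $n$-centre problem\\ at negative energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the planar problem of $n\ge3$ fixed centres, with arbitrary
positive masses and arbitrary positions. At negative energy,
non-integrability has so far been obtained by perturbative or convexity
arguments. Here we prove that the level of energy $E$ has no non-constant
real-analytic first integral, for all but countably many $E$ between the
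largest critical value of the potential and zero. No small parameter is
involved. We show that an integrable level contains an odd set of resonant
tori which separate ends of its universal cover, and we continue these tori in
the energy up to a level where they cannot exist. The continuation rests on an
a priori bound for the action, which we derive from Arnold's helicity
inequality and Gromov's holomorphic discs.

\vskip 0.3cm
\noindent
{\bf keywords:} Centre problem, Regularisation, Non-integrability, Resonant tori.
\end{abstract}

\section{Introduction}
A particle moves in the plane $\R^2=\C$, attracted by $n\ge3$ centres with
distinct fixed positions $c_1,\dots,c_n$ and masses $m_j>0$. The Hamiltonian is
\[
H=\frac{|p|^2}{2}-U(z)\,,\qquad U(z)=\sum_{j=1}^n\frac{m_j}{|z-c_j|}\ .
\]
A motion of energy $E<0$ is confined to the Hill region $\{U\ge -E\}$. Let
$E_c$ be the largest critical value of $-U$. The critical points lie in the
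convex hull of the centres, so
\[
E_c\le-\frac{m_1+\dots+m_n}{\max_{i,j}|c_i-c_j|}\ .
\]
For $E_c<E<0$ the Hill region is a disc containing all the centres. If the
centres are collinear, $E_c$ is exactly the energy at which the Hill region
becomes connected.

For $E>0$, Bolotin \cite{Bo} proved that there is no non-constant analytic
first integral on the energy level; see also \cite{KK}. His obstruction is
topological: after regularisation, the motion is a geodesic flow on a surface
of negative Euler characteristic.

For $E<0$ the Jacobi metric degenerates on the boundary of the Hill region,
and this argument fails. Chaotic motions of the 3-centre problem at small
negative energies were found by Bolotin and Negrini \cite{BN} when one centre
is far away, and by Dimare \cite{Di} when one centre is weak. Soave and
Terracini \cite{ST} obtained symbolic dynamics for arbitrary masses and
positions when $|E|$ is small enough; see also \cite{BCT}. Bolotin and Kozlov
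\cite{BK} obtain chaos whenever the centres lie in a geodesically convex domain
inside the Hill region. They point out that their topological methods give only
finitely many periodic orbits once the boundary of the Hill region has to be
taken into account. Indeed, there are integrable systems whose Hill regions
have arbitrarily many holes \cite{RT}. Differential Galois theory has also been
applied to the $n$-centre problem \cite{Sh}, but it concerns integrals of the
complexified system.

We extend Bolotin's theorem to the whole interval $(E_c,0)$, up to a countable
set of energies, with no condition on the masses or on the positions. The idea
is to transport an obstruction from one level to another. An integrable level
contains \emph{resonant tori}, that is, tori filled with periodic orbits.
Outside a countable set of energies, every such torus persists when the energy
changes. We select tori which separate ends of the universal cover of the
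level, and we show that they cannot all disappear. They must then reach
energies close to zero, where minimal geodesics forbid them.

Analyticity in a parameter has been applied to tori of periodic orbits by
Arnaud, Massetti and Sorrentino \cite{AMS} and by Fierobe and Sorrentino
\cite{FS}, for twist maps. There the tori are graphs and satisfy a priori
estimates. We have no twist condition: our tori may merge, become singular and
change their isotopy class. We handle this by a parity argument, as in analytic
global bifurcation theory \cite{Da}. The main difficulty is to prevent the
period from going to infinity. For this we combine the helicity inequality of
Arnold \cite{AK} with a variant of the argument by which Gromov \cite{Gr} and
Chekanov \cite{Ch} produce holomorphic discs. That a topologically essential
neck cannot be too thin is an idea of Eliashberg and Hofer \cite{EH}. The
description of an integrable level by the graph of its level sets goes back to
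Fomenko; see \cite{GHS} for Reeb flows.

We do not prove that the topological entropy is positive, we do not treat the
energies $E\le E_c$, and we do not know whether exceptional energies really
occur.

In Section~\ref{sec:def} we state the results. In Section~\ref{sec:reg} we
regularise the problem and study families of periodic orbits. In
Section~\ref{sec:tori} we construct the resonant tori of an integrable level.
Section~\ref{sec:bound} contains the a priori bound, and
Section~\ref{sec:cont} the continuation argument. The lemma on holomorphic
discs is proved in Appendix~\ref{app:disc}.

\section{Basic definitions and theorems}
\label{sec:def}
An energy level is called \emph{integrable} if it carries a non-constant
real-analytic function which is constant along the orbits. The function is only
required to exist on that level. Our main result is the following.

\begin{theorem}
\label{main}
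Let $n\ge3$, and fix any positive masses and any distinct positions of the
centres. Then the level $\{H=E\}$ of the planar $n$-centre problem is
integrable for at most countably many $E\in(E_c,0)$.
\end{theorem}

We deduce it from a statement on families of natural systems. Let $\Sigma$ be a
connected, non-compact, oriented, real-analytic Riemannian surface with
non-abelian fundamental group $G$. Let $J$ be an open interval and let $W_E(q)$
be a real-analytic function of $(E,q)\in J\times\Sigma$. We consider the flow
of the Hamiltonian $|p|^2/2-W_E(q)$ on its zero level $M_E\subset T^*\Sigma$,
under two assumptions.
\begin{itemize}
\item[(H1)] Zero is a regular value of each $W_E$, and the set
$D_E=\{W_E\ge0\}$ is a deformation retract of $\Sigma$. The union of the $D_E$
over any compact subinterval of $J$ is compact.
\item[(H2)] For one value $E_1\in J$, every non-trivial free homotopy class of
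loops in $\Sigma$ contains the projection of a closed orbit of $M_{E_1}$.
\end{itemize}

\begin{theorem}
\label{general}
Under (H1) and (H2), the level $M_E$ is integrable for at most countably many
$E\in J$.
\end{theorem}

\begin{remark}
Assumption (H2) cannot be dropped. Let $f\ge0$ be a polynomial whose critical
points are three zeros and two maxima of height $1$. Put $W_E=E-f(x)-f(y)$ for
$1<E<2$, on the plane with the four local minima of $W_E$ removed. Then (H1)
holds and every level is integrable.
\end{remark}

We are going to use the following known facts.
\begin{itemize}
\item[(A)] A continuous subanalytic function on a compact subanalytic set can
be triangulated. It is subanalytically trivial over each interval of the
complement of a finite set. The curves of a bounded subanalytic family have
uniformly bounded length. See \cite{DM,Shi}.
\item[(B)] In a triangulation of a real-analytic set of dimension at most $d$,
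every $(d-1)$-simplex is a face of an even number of $d$-simplices \cite{Su}.
\item[(C)] On a closed oriented Riemannian 3-manifold there is a constant $C$
such that $|\int\beta\wedge d\beta|\le C\|d\beta\|^2_{L^2}$ for every 1-form
$\beta$ with $\beta,d\beta\in L^2$. This is the helicity inequality
\cite[Ch.~III]{AK}, a consequence of the Hodge decomposition.
\item[(D)] Let $f_1,f_2:[0,1]\to[a,b]$ be continuous and piecewise strictly
monotone, with $f_i(0)=a$ and $f_i(1)=b$. Then $f_1\circ u_1=f_2\circ u_2$ for
some continuous maps $u_1,u_2$ of $[0,1]$ to itself which fix both endpoints.
This is the mountain climbing theorem \cite{Wh}.
\end{itemize}

\section{Periodic orbits of the regularised problem}
\label{sec:reg}
\subsection{Regularisation}
We use the global Levi-Civita regularisation, as in \cite{Bo,KK}. Set
\[
\Sigma=\Big\{(z,y)\in\C^2:\ y^2=\prod_{j}(z-c_j)\Big\}\,,\qquad
W_E=(E+U)\,|y|^2\,,
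\]
and give $\Sigma$ the flat metric $|dz/y|^2$. Near a branch point, $y$ is a
local coordinate and $z-c_j$ is $y^2$ times a non-vanishing holomorphic
function. So the metric is regular there, and $W_E$ is analytic and positive.
Since $\chi(\Sigma)=2-n$, the group $G$ is free of rank $n-1\ge2$.

\begin{lemma}
\label{regularise}
This family satisfies (H1) and (H2) on $J=(E_c,0)$. If $\{H=E\}$ is integrable,
so is $M_E$.
\end{lemma}
\begin{proof}
For $E\in J$ the function $U$ has no critical points in $\{U\le-E\}$. Its
gradient flow retracts the plane onto the Hill region, and this retraction
lifts to $\Sigma$. This gives (H1).

Fix $r>2\max|c_j|$. On the circle $|z|=r$ we have
\[
2U+z\cdot\nabla U=\sum_j m_j\,\frac{2|z-c_j|^2-z\cdot(z-c_j)}{|z-c_j|^3}>0\ .
\]
So, for $E_1<0$ close to zero, $E_1+U>0$ on the disc $|z|\le r$ and
$2(E_1+U)+z\cdot\nabla U>0$ on its boundary. This means that the disc is
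strictly convex for the Jacobi metric (compare \cite{BK}). Its preimage in
$\Sigma$ is a compact deformation retract with convex boundary. Minimising the
length in a free homotopy class gives (H2).

The regularised Hamiltonian is the pull-back of $|y|^2(H-E)$. So an integral on
$\{H=E\}$ gives an integral on $M_E$ minus the circles over the branch points.
The flow is nowhere tangent to these circles. In a flow box around one of their
points, the values of the integral on the incoming and on the outgoing face are
two analytic functions of the transverse coordinates. They agree off a curve,
hence everywhere. So the integral extends analytically.
\end{proof}

Thus Theorem~\ref{main} follows from Theorem~\ref{general}, and from now on we
work under (H1) and (H2). It is enough to consider a compact interval
$J_0\subset J$ with $E_1$ in its interior. All constants will be uniform in
$E\in J_0$.

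\subsection{The universal cover}
The levels $M_E$ form a locally trivial family of closed 3-manifolds. The
projection $M_E\to D_E$ is a circle bundle whose fibres over the boundary are
collapsed. Hence $\pi_1(M_E)=G$, which is free of finite rank at least two. The
preimage $Y=Y_E$ of $M_E$ in $T^*\widetilde\Sigma$ is its universal cover.

Let $\theta=p\,dq$ and consider on $M_E$ the form
$\alpha=\theta+\delta_0\,d\langle p,\nabla W_E\rangle$. Its value on the
Hamiltonian vector field is
\[
|p|^2+\delta_0\big(|\nabla W_E|^2+\mathrm{Hess}\,W_E(p,p)\big)\,,
\]
which is positive for a small $\delta_0>0$, by (H1). So $\alpha$ is an analytic
contact form. We put $\Omega=d\alpha$ and reparametrise the flow as the Reeb
flow $\varphi^t$ of $\alpha$, with generator $X$. Then the period of a closed
orbit is its action. The involution $R(q,p)=(q,-p)$ satisfies
$R^*\alpha=-\alpha$. It commutes with $G$, and rotating $p$ shows that it is
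isotopic to the identity, both on $M_E$ and on $Y$.

Since $H_1(Y)=0$, two disjoint 1-cycles of $Y$ have a linking number $\lk$. For
$1\ne g\in G$, a \emph{$g$-line} is a $g$-invariant lift to $Y$ of a loop in
the class $g$. Any two $g$-lines are properly homotopic. We say that a compact
2-cycle mod $2$ \emph{separates $g$} if its intersection number with the
$g$-lines is odd.

\begin{lemma}
\label{torus}
An embedded torus $T\subset Y$ divides $Y$ into two sides $V^\pm$, and
$H_1(V^\pm)\cong\Z$. There is a basis $\mu^-,\mu^+$ of $H_1(T)$ such that
$\mu^\pm$ bounds in $V^\pm$ and generates $H_1(V^\mp)$. The signs can be chosen
so that
\begin{equation}
\label{product}
\lk(c,c')=[c]\,[c']\qquad\text{for cycles } c\subset V^-,\ c'\subset V^+\,,
\end{equation}
where $[c],[c']\in\Z$ are the homology classes.
\end{lemma}
\begin{proof}
The torus separates because $Y$ is simply connected. The map
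$H_2(Y)\to H_1(T)$ of the Mayer--Vietoris sequence vanishes: a class in its
image has zero intersection with every cycle of $T$, as these cycles bound in
$Y$. So $H_1(T)\cong H_1(V^-)\oplus H_1(V^+)$. Two cycles of $T$ which bound on
the same side have zero intersection number, so both summands have rank one.
Finally, (\ref{product}) holds for the generators because
$\mu^-\cdot\mu^+=\pm1$.
\end{proof}

In particular, two parallel loops on $T$ in the class $a\mu^-+b\mu^+$ have
linking number $ab$.

\subsection{Families of periodic orbits}
Let $P_E=\{(y,\tau)\in Y_E\times(0,\infty):\ \varphi^\tau(y)=y\}$. We regard
its points as loops, possibly multiply covered. The union $P$ of the $P_E$ is a
real-analytic set, and the part of $P/G$ where $\tau$ is at most a given number
is compact. Closed orbits are critical points of the action, so $\tau$ is
constant on each connected component of $P_E$.

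Consider a loop which covers $j$ times a simple orbit with return map $f$. Near
it, $P_E$ is the suspension of the fixed set of $f^j$. This set has dimension
at most one. Otherwise $\varphi^\tau$ would be the identity on $Y$, by
analyticity. Then $Y$ would be fibred by circles over a simply connected
surface and would have at most one end, whereas $G$ has infinitely many. Hence
\[
\dim P_E\le2\,,\qquad \dim P\le3\ .
\]

We call \emph{family} a connected component $Z$ of $P_E$ which contains more
than one orbit, and we identify it with its image in $Y$. Its orbit space is a
connected graph. By (B), a compact family is a 2-cycle mod $2$.

\begin{lemma}
\label{families}
Let $Z,Z'$ be families with the same $E$, possibly equal.
\begin{itemize}
\item[i)] The linking number of a loop of $Z$ and a loop of $Z'$ with different
images depends only on $Z$ and $Z'$. We denote it by $\lk(Z,Z')$, and we put
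$s(Z)=\lk(Z,Z)$.
\item[ii)] If $s(Z)\ne0$, then $Z$ is compact and disjoint from its translates.
Its diameter is bounded in terms of its period, and the set
$\mathcal G(Z)=\{h\in G\setminus\{1\}:\ \lk(Z,hZ)\neq0\}$ is finite.
\end{itemize}
\end{lemma}
\begin{proof}
The linking number is symmetric and locally constant. The space of unordered
pairs of distinct points of a connected graph is connected. This proves (i) for
$Z=Z'$. The case of disjoint $Z,Z'$ is clear. If $Z$ and $Z'$ share an orbit,
suitable multiples of their loops lie in a single family, and we are back in
the first case.

A loop of bounded length in $Y$ bounds a disc of bounded diameter, since $G$
acts cocompactly. So linked loops of bounded period are at bounded distance.
This bounds the diameter of $Z$ and shows that $\mathcal G(Z)$ is finite. If
$hZ$ meets $Z$ then $hZ=Z$, and $h=1$ because $G$ has no torsion.
\end{proof}

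Along $Y$, the tangent bundle of $T^*\widetilde\Sigma$ is the sum of the
contact bundle $\xi=\ker\alpha$ and of a trivial plane bundle containing $X$.
So $\xi$ is trivial, and we fix a trivialisation which is continuous in $E$.
Let $\nu$ be the rotation number of the linearised flow on $\xi$ along a loop,
counted in full turns. It is a continuous function on $P$. On a family the
linearised return map has the eigenvalue $1$, so $\nu$ takes a constant integer
value $\nu(Z)$.

\subsection{Rounding of singular families}
A family need not be a smooth surface. The next lemma replaces it by a torus.

\begin{lemma}
\label{rounding}
Let $Z$ be a family with $s(Z)\ne0$ which separates $g$, and let $\delta>0$.
There are a smooth embedded torus $T\subset Y$, a $G$-invariant 1-form $\kappa$
and a vector field $X_0$ on $Y$ such that:
\begin{itemize}
\item[i)] $T$ lies within $\delta$ of $Z$, is disjoint from its translates and
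separates $g$;
\item[ii)] $\|\kappa\|_{C^1}<\delta$, and $\alpha+\kappa$ is closed on $T$;
\item[iii)] $|X_0-X|<\delta$, and $T$ is fibred by closed orbits of $X_0$;
\item[iv)] $T$ contains an annulus of orbits of $Z$ near which $\kappa=0$ and
$X_0=X$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\tau$ be the period of $Z$. Off finitely many orbits, $Z$ is a smooth
surface. Let $\gamma$ be one of these orbits, with minimal period $\tau/j$ and
return map $f$. The linear part of $f^j$ is the identity, since otherwise the
fixed set of $f^j$ would be a smooth curve.

On the universal cover of a tube around $\gamma$, take coordinates
$e=(t,w)\in\R\times\R^2$ adapted to the linearised flow on $\xi$. Then
$X=\partial_t+O(|w|^2)$, and the deck transformation is
$(t,w)\mapsto(t+\tau/j,Aw)$, where $A$ is a rotation with $A^j=1$. Replace $e$
by
\[
\bar e(y)=\frac1\tau\int_0^\tau\big(e(\varphi^sy)-(s,0)\big)\,ds\ .
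\]
These coordinates are again equivariant, and $\bar e=e+O(|w|^2)$. Moreover
$X\bar e=(e\circ\varphi^\tau-e)/\tau$, which equals $(1,0)$ on $Z$. So, in the
new coordinates, $X_1=\partial_t$ generates a circle action $\psi^t$ of period
$\tau$, and $X_1-X$ is $O(|w|^2)$ and vanishes on $Z$.

The form $\eta=\iota_{X_1}\Omega$ is $O(|w|^2)$ and vanishes at the points of
$Z$. Denote averages under $\psi$ by a bar. Then
\[
\bar\Omega-\Omega=d\eta_1\,,\qquad
\eta_1=\frac1\tau\int_0^\tau(\tau-t)\,(\psi^t)^*\eta\,dt\ .
\]
The form $\iota_{X_1}\bar\Omega=\bar\eta$ is closed and annihilates $X_1$. So
it equals $dh$, where $h$ is invariant, is $O(|w|^3)$ and vanishes on $Z$. Put
$\kappa_0=\eta_1+h\,dt$. This form is $O(|w|^2)$, vanishes at the points of
$Z$, and satisfies $\iota_{X_1}(\Omega+d\kappa_0)=0$.

Let $\chi$ be a cut-off equal to $1$ for $|w|\le r$ and to $0$ for $|w|\ge2r$,
at scale $r$. Set $\kappa=\chi\kappa_0$ and $X_0=X+\chi(X_1-X)$. Do the same at
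the other singular orbits and extend equivariantly. Then
$\|\kappa\|_{C^1}=O(r)$. The form $\alpha+\kappa$ is closed on the sheets of
$Z$, and also on every $\psi$-invariant surface in $\{|w|\le r\}$.

As $Y$ is simply connected, $Y\setminus Z$ can be coloured black and white so
that the colour changes across every sheet. Round off the corner of each black
sector, in a $\psi$-invariant way, inside $\{|w|\le r\}$. The boundary of the
black region becomes a smooth compact two-sided surface. It is fibred by orbits
of $X_0$ and is homologous to $Z$ mod $2$. So it is a union of tori, one of
which separates $g$. This torus is not contained in one of the tubes, which
gives (iv). For small $r$ it has all the required properties.
\end{proof}

\section{Construction of resonant tori}
\label{sec:tori}
In this section we fix an integrable level $M=M_{E_0}$ and prove the following.

\begin{proposition}
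\label{odd}
There are $g\ne1$ and a finite set $\mathcal S$ of families in $P_{E_0}$, with
an odd number of elements, such that:
\begin{itemize}
\item[i)] every $Z_0\in\mathcal S$ has $s(Z_0)\neq0$ and separates $g$;
\item[ii)] if $Z_0\in\mathcal S$, and a family $Z$ in $P_{E_0}$ separates $g$
and satisfies $s(Z)=\lk(Z,Z_0)=s(Z_0)$, then $Z\in\mathcal S$.
\end{itemize}
\end{proposition}

\subsection{The tree of level sets}
Let $F$ be a non-constant analytic integral. The integrals $F+F\circ R$ and
$F\cdot(F\circ R)$ are not both constant, so we may assume $F\circ R=F$. We
lift $F$ to $Y$ and call \emph{leaves} the connected components of its level
sets in $Y$.

A regular level component in $M$ is an invariant torus. Near it we can write
$\Omega=dF\wedge\eta$. On each torus, $\eta$ and $\alpha$ are closed and
independent, with $\eta(X)=0$ and $\alpha(X)=1$. So the flow on it is linear.
It follows that every family lies in a leaf. Otherwise it would meet an
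interval of regular leaves, all their orbits would have the same period, and
$P_{E_0}$ would have dimension three.

By (A), the space of leaves is a graph $\Gamma$ with finitely many $G$-orbits
of edges, and the edges consist of regular leaves. It is a tree, since $Y$ is
simply connected. The stabiliser of an edge is the image of the fundamental
group of a torus, so it is abelian. If the leaves of an edge are compact then,
again by (A), their union is bounded, and each homology class of these tori is
represented by loops of uniformly bounded length.

\begin{lemma}
\label{leaf}
Let $\Phi$ be a leaf.
\begin{itemize}
\item[i)] If $\eta$ is a closed 1-form near $\Phi$, the time average of
$\eta(X)$ is the same along all the bounded orbits of $\Phi$.
\item[ii)] If $R\Phi=\Phi$, then $\Phi$ is not invariant under the whole group
$G$.
\end{itemize}
\end{lemma}
\begin{proof}
The image of $\Phi$ in $M$ is locally the product of an interval and of the
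germ of a proper analytic subset of the plane. So it is either a smooth closed
surface, or the union of finitely many singular closed orbits and of smooth
pieces. Each piece can be completed by boundary circles which cover singular
orbits. It then carries a flow without fixed points, so it is an annulus or a
M\"obius band. The form $\alpha$ is closed on each piece. Since $G$ has no
torsion and $\Phi$ is connected, there are three cases.

(a) \emph{$\Phi$ is a smooth surface.} Its stabiliser is virtually abelian,
which gives (ii). If $\Phi$ is compact, it is a torus with a closed 1-form
transverse to the flow, and (i) follows from the uniqueness of Poincar\'e's
rotation number. If $\Phi$ is not compact, its first Betti number is at most
one. If it contains a bounded orbit, $\alpha$ is not exact on it. So
$\eta=k\alpha+df$ on $\Phi$, and the average is $k$.

(b) \emph{The singular orbits lift to lines and the pieces lift to strips.}
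There is no bounded orbit. The stabilisers of these lines are commensurable
infinite cyclic groups. A non-abelian free group does not commensurate an
infinite cyclic subgroup, which gives (ii).

(c) \emph{The singular orbits and the pieces lift to compact sets.} On each
completed piece $\eta=k\alpha+df$. Adjacent pieces share a closed orbit, so $k$
does not depend on the piece. This proves (i). In the same way, any two
singular orbits of $\Phi$, divided by their periods, are homologous in $\Phi$
over $\R$.

It remains to prove (ii) in case (c). Let $S$ be a smooth real 2-chain, in
general position, whose boundary is a singular orbit of $\Phi$ divided by its
period. Then $\int_S\Omega=1$. Let $u$ be a smooth function of $F$ which
vanishes near the value $F(\Phi)$, and equals $1$ outside an interval so small
that $\int_Su\,\Omega\neq0$. For a component $V$ of $Y\setminus\Phi$, let $u_V$
equal $u$ on $V$ and $0$ elsewhere. Put
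\[
f(V)=\int_S(u_V+u_{RV})\,\Omega\ .
\]
The integrand is closed, because $u_V$ is a first integral, and it vanishes
near $\Phi$. It changes sign under $R$, which is isotopic to the identity, so
its integral over any 2-cycle is zero. Therefore $f(V)$ depends neither on $S$
nor on the chosen orbit.

If $\Phi$ were $G$-invariant, $f$ would be $G$-invariant too. But $f$ has
finite support and non-zero sum. So a subgroup of finite index would preserve
some $V$, and hence an edge of $\Gamma$. This is impossible, since edge
stabilisers are abelian.
\end{proof}

\begin{lemma}
\label{axis}
Some $g\in G$ acts by a non-trivial translation along a line of $\Gamma$ whose
edges consist of compact tori.
\end{lemma}
\begin{proof}
The maps $R$ and $h\in G$ preserve $F$, so they act on $\Gamma$ without
inversions. Since $R$ has fixed points in $Y$, its fixed set in $\Gamma$ is a
non-empty $G$-invariant subtree $\Gamma^R$.

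A leaf on an edge of $\Gamma^R$ covers an $R$-invariant torus of $M$. The
involution $R$ preserves the orientation of this torus, since it preserves $F$
and the orientation of $M$. It reverses the non-zero cohomology class of
$\alpha$. So it acts as $-1$ on the first homology of the torus. As $R$ is
isotopic to the identity, every loop of the torus is conjugate in $G$ to its
inverse. In a free group this forces it to be trivial. So the leaf is compact.

By Lemma~\ref{leaf}, $G$ has no fixed point in $\Gamma^R$. A finitely generated
group acting on a tree without inversions and without a fixed point contains an
element which translates along a line \cite[\S I.6.5]{Se}.
\end{proof}

\subsection{Proof of Proposition~\ref{odd}}
Parametrise the line of Lemma~\ref{axis} by $t\in\R$, with the vertices at the
integers, and let $\Phi_t$ be the corresponding leaf. For $t\notin\Z$ it is a
torus. We denote by $V_t^+$ and $V_t^-$ its sides containing the later and the
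earlier leaves. The union of all the $\Phi_t$ contains a $g$-line, and each of
these tori separates $g$.

Call two of the tori \emph{linked} if they carry cycles with non-zero linking
number. Tori on the same edge are linked. By (\ref{product}), for $t<t'<t''$
the tori $\Phi_t$ and $\Phi_{t''}$ are linked if and only if $\Phi_{t'}$ is
linked with both. Tori far apart are not linked, because every cycle bounds a
compact chain. So there is a bounded interval $(t_-,t_+)$, with integer ends,
whose tori are linked with each other and with no torus outside it.

Let $c^-$ be a generator of $H_1(V_t^-)$ lying on a torus of the first edge of
this interval. Let $c^+$ be a generator of $H_1(V_t^+)$ lying on a later torus
of the last edge. Put
\[
w^+=\lk(c^-,\cdot)\,,\qquad w^-=\lk(\cdot,c^+)\,,\qquad K=\lk(c^-,c^+)\ne0\ .
\]
We may slide $c^\mp$ along their edges towards $t_\mp$. Then $w^+$ is a
cohomology class on $\bigcup_{t>t_-}V_t^+$, and $w^-$ is a class on
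$\bigcup_{t<t_+}V_t^-$. By (\ref{product}), if a torus separates $c^-$ and a
cycle $\sigma$ from $c^+$ and a cycle $\sigma'$, then
\begin{equation}
\label{rankone}
K\,\lk(\sigma,\sigma')=w^-(\sigma)\,w^+(\sigma')\ .
\end{equation}

Represent $w^\pm$ by closed forms, and let $w^\pm(t)$ be their time averages
along the bounded orbits of $\Phi_t$, given by Lemma~\ref{leaf}. These
functions are smooth on the edges. They are continuous at the vertices, because
invariant probability measures on the nearby tori accumulate on compactly
supported invariant measures on the vertex leaf. By the choice of the interval,
$w^+(t)=0$ for $t>t_+$, and hence for $t\ge t_+$. Likewise $w^-(t)=0$ for
$t\le t_-$.

On each edge of $(t_-,t_+)$, the map $(w^+,w^-):H_1(\Phi_t;\R)\to\R^2$ is a
fixed isomorphism. The class of $\alpha$ is bounded along the edge, and it
takes the value $1$ on the asymptotic class of the flow. So the vector
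$(w^+(t),w^-(t))$ stays away from zero. Its direction is therefore a continuous
path
\[
\rho:[t_-,t_+]\to\R P^1\,,\qquad \rho(t_-)=[1:0]\,,\quad\rho(t_+)=[0:1]\ .
\]

Away from the values of $\rho$ at the vertices, its regular values form an open
dense set, by Sard's theorem. Choose a rational such value on each of the two
arcs which join $[1:0]$ to $[0:1]$. Each has finitely many preimages, and the
total number of preimages is odd. So one of the two values, say $\rho_0$, has
an odd number of preimages.

The tori with $\rho(t)=\rho_0$ are filled with closed orbits. Choose an integer
vector $v$ in the direction $\rho_0$ which is sufficiently divisible. Then on
each of these tori there is exactly one period whose loops $\sigma$ satisfy
$(w^+(\sigma),w^-(\sigma))=\pm v$. Let $\mathcal S$ be the set of these tori,
with these periods. Both coordinates of $v$ are non-zero, so (\ref{rankone})
gives (i).

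Now let $Z_0$ and $Z$ be as in (ii), with loops $\sigma_0$ and $\sigma$, and
let $Z_0=\Phi_{t_0}$. The family $Z$ lies in a leaf and meets every $g$-line,
so $Z\subset\Phi_t$ for some $t$. If $t=t_0$, the equality $s(Z)=s(Z_0)$ forces
the periods to agree, and $Z=Z_0$. Suppose $t>t_0$; the other case is
symmetric. By (\ref{rankone}),
\[
w^-(\sigma_0)\,w^+(\sigma)=K\,\lk(Z_0,Z)=K\,s(Z_0)=w^-(\sigma_0)\,w^+(\sigma_0)\ne0\ .
\]
So $w^+(\sigma)=w^+(\sigma_0)\neq0$, and in particular $t<t_+$. The torus given
by Lemma~\ref{rounding} for $Z$ separates $c^-$ from $c^+$. Applying
(\ref{rankone}) to it, we get $w^-(\sigma)w^+(\sigma)=Ks(Z)=Ks(Z_0)$. Hence
also $w^-(\sigma)=w^-(\sigma_0)$. Thus $\rho(t)=\rho_0$, so $t$ is not a vertex
and $Z\in\mathcal S$. \hfill$\square$

\section{A priori bound for the period}
\label{sec:bound}
The following estimate does not assume integrability, and it is the core of the
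proof.

\begin{proposition}
\label{apriori}
Fix $g\ne1$, integers $s\ne0$ and $\nu$, and a finite set $\mathcal G\subset G$.
The families $Z$, with $E\in J_0$, which separate $g$ and satisfy
\[
s(Z)=s\,,\qquad\nu(Z)=\nu\,,\qquad\mathcal G(Z)=\mathcal G
\]
have uniformly bounded period.
\end{proposition}

We will bound the two actions $I^\pm$ of the rounded torus along $\mu^\pm$. The
helicity inequality bounds their product. A holomorphic disc then prevents
either of them from being large.

\subsection{The helicity bound}
\begin{lemma}
\label{helicity}
Let $G'$ be a normal subgroup of finite index in $G$. There is a constant $C_1$
with the following property. Let $T\subset Y$ be a torus disjoint from its
translates, and suppose that no cycle on $T$ links a cycle on $hT$, for
$1\neq h\in G'$. Let $\alpha'$ be a $G$-invariant 1-form, closed on $T$, with
$\|\alpha'-\alpha\|_{C^1}\le1$. Then the numbers $I^\pm=\int_{\mu^\pm}\alpha'$
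satisfy $|I^-I^+|\le C_1$.
\end{lemma}
\begin{proof}
Put $\Omega'=d\alpha'$. Let $\varepsilon$ be the function on $Y$, with values
$\pm1$, which changes sign exactly across the tori $hT$, $h\in G'$, and equals
$1$ next to $T$ in $V^+$. For $h\in G'$ we have
$\varepsilon\circ h=\varepsilon_h\,\varepsilon$ with $\varepsilon_h=\pm1$. So
$\varepsilon$ descends to a cover $M'$ of $Y/G'$ of degree $k\le2$. There are
only finitely many such covers.

A class in $H^1(T;\R)$ which vanishes on $\mu^\pm$ extends to a compactly
supported closed form on the closure of $V^\pm$: take a multiple of the form
dual to a surface bounded by $\mu^\pm$. So we can write
$\alpha'|_T=\eta^++\eta^-$, with $\eta^\pm$ closed and compactly supported on
the closure of $V^\pm$. Then $\int_T\eta^+\wedge\eta^-=\pm I^-I^+$.

Let $\zeta$ equal $\eta^+$ on $V^+$ and $-\eta^-$ on $V^-$. Its tangential jump
across $T$ is $\alpha'|_T$. Therefore the form
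\[
\beta=\varepsilon\alpha'-2\sum_{h\in G'}\varepsilon_h\,h_*\zeta
\]
has no tangential jumps. It descends to $M'$, and $d\beta=\varepsilon\Omega'$
in the sense of distributions. Unfolding the sum, we obtain
\[
\int_{M'}\beta\wedge d\beta=\int_{M'}\alpha'\wedge\Omega'
-2k\int_Y\varepsilon\,\zeta\wedge\Omega'\ .
\]

In the last integral we may replace $\varepsilon$ by the function equal to
$\pm1$ on $V^\pm$. Indeed, the difference is a finite combination of integrals
of $\zeta\wedge\Omega'$ over the sides of the tori $hT$, $h\ne1$, which do not
contain $T$. By Stokes' theorem these integrals equal
$\pm\int_{hT}\zeta\wedge\alpha'$. They vanish, because $\alpha'$ is closed on
$hT$ and the periods of $\zeta$ on $hT$ are multiples of linking numbers with
cycles on $T$. Orienting $T$ as the boundary of $V^+$, we are left with
\[
\int_{V^+}\eta^+\wedge\Omega'+\int_{V^-}\eta^-\wedge\Omega'
=-2\int_T\eta^+\wedge\eta^-\ .
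\]
Hence $\int_{M'}\beta\wedge d\beta=\int_{M'}\alpha'\wedge\Omega'\pm4kI^-I^+$.
Since $|d\beta|=|\Omega'|$ is bounded, the lemma follows from (C).
\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}
The second ingredient is proved in Appendix~\ref{app:disc}.

\begin{lemma}
\label{disc}
Fix $g\neq1$. There are positive constants $c_2,C_2,\delta_2$ with the
following property. Let $T\subset Y_E$ be a torus which separates $g$. Let
$L\subset T^*\widetilde\Sigma$ be an embedded Lagrangian torus, obtained from
$T$ by an isotopy which moves no point by more than $\delta_2$. Then some class
in $H_1(L)$ has Maslov index $2$, and the integral of $\theta$ over it lies in
$[c_2,C_2]$.
\end{lemma}

Let $Z$ be as in the proposition, with period $\tau$. Apply
Lemma~\ref{rounding} with $\delta$ small, and put $\alpha'=\alpha+\kappa$ and
$I^\pm=\int_{\mu^\pm}\alpha'$. Let $\sigma=a\mu^-+b\mu^+$ be a loop of $Z$ in
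the annulus given by Lemma~\ref{rounding}(iv). Then
\[
ab=s\,,\qquad\tau=aI^-+bI^+\ .
\]
So it suffices to bound $I^-$ and $I^+$.

Free groups are residually finite, so there is a normal subgroup $G'$ of finite
index which misses $\mathcal G$. For $1\ne h\in G'$ we have
$\lk(\sigma,h\sigma)=0$. Since $a$ and $b$ are non-zero, $\sigma$ has a
non-zero class on both sides of $T$. By Lemma~\ref{torus}, no cycle on $T$
links a cycle on $hT$. Lemma~\ref{helicity} now gives
\begin{equation}
\label{prodbound}
|I^-I^+|\le C_1\ .
\end{equation}

Near $Z$, extend $\kappa$ to a compactly supported form on
$T^*\widetilde\Sigma$ with small $C^1$ norm. Then $T$ is Lagrangian for
$d(\theta+\kappa)$. Moser's isotopy moves it slightly to a torus $L$ which is
Lagrangian for $d\theta$. The Maslov class $m$ is unchanged, and the periods of
$\theta$ on $L$ are those of $\alpha'$ on $T$.

The characteristic field of $d\alpha'$ and the field $X_0$ are both tangent to
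$T$ and close to $X$. So $m$ is twice the winding number of the line $TT/X_0$
in the trivialised bundle $TY/X_0\cong\xi$. Along $\sigma$ this line is
invariant under the linearised flow. Writing $m^\pm=m(\mu^\pm)$, and choosing
the orientation of $\xi$ suitably, we get
\begin{equation}
\label{maslov}
am^-+bm^+=2\nu\ .
\end{equation}

We claim that $m^\pm\ne0$. As $a\ne0$, we can represent $\mu^+$ by a simple
curve transverse to the fibres of $T$. It bounds an embedded oriented surface
$S\subset V^+$. The number $m^+/2$ is, up to sign, the Euler number of $TY/X_0$
on $S$ relative to the tangent of $\partial S$. Adding a trivial line bundle to
$TY/X_0$ or to $TS$ gives the same bundle $TY|_S$, with the same framing on the
boundary. Comparing the relative Stiefel--Whitney classes, we get
$m^+/2\equiv\chi(S)\equiv1$ mod $2$. The same holds for $m^-$.

By Lemma~\ref{disc}, there are integers $k,l$ with
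\begin{equation}
\label{discclass}
km^-+lm^+=2\,,\qquad c_2\le kI^-+lI^+\le C_2\ .
\end{equation}
Suppose that $|I^-|\to\infty$ along a sequence of such families. Then
$I^+\to0$, by (\ref{prodbound}). If $k=0$, then $|l|\le2$ and the action in
(\ref{discclass}) tends to zero, which is impossible. So eventually $k\ne0$,
and the bound on the action gives $|l/k|\to\infty$. Eliminating $m^-$ between
(\ref{maslov}) and (\ref{discclass}), we find
\[
\Big(a\,\frac lk-b\Big)\,m^+=\frac{2a}{k}-2\nu\ .
\]
The right side is bounded, since $|a|,|b|\le|s|$. The left side is unbounded,
since $a$ and $m^+$ are non-zero integers. This contradiction bounds $I^-$, and
$I^+$ is treated in the same way. \hfill$\square$

\section{Continuation in the energy}
\label{sec:cont}
For each integer $N$, apply (A) to the function $E$ on the compact subanalytic
set $\{\tau\le N\}\subset P/G$. Let $\Xi_N$ be the resulting finite subset of
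$J_0$, enlarged by $E_1$ and by the endpoints of $J_0$. We will show that no
$E_0\in J_0$ outside the countable set $\bigcup_N\Xi_N$ is integrable.

Suppose that such an $E_0$ is integrable. Reversing the parameter if necessary,
we assume $E_0<E_1$. Take $g$ and $\mathcal S$ from Proposition~\ref{odd}. Fix
$N$ larger than the bounds which Proposition~\ref{apriori} gives for the
invariants $s,\nu,\mathcal G$ of the members of $\mathcal S$.

\subsection{The graph of families}
Call a family \emph{admissible} if it has $s\ne0$, separates $g$ and has period
at most $N$. Cut $[E_0,E_1]$ at the points of $\Xi_N$. Over each of the
resulting open intervals, the components of $\{\tau\le N\}\subset P_E$ move by
a trivialisation, which preserves admissibility. We call \emph{arc} each
one-parameter set of admissible families obtained in this way.

Let $E$ tend to an endpoint $E_*$ of the interval. The families of an arc have
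bounded diameter, by Lemma~\ref{families}. They contain a point which
converges, since a bounded subanalytic curve in $P/G$ has a limit. So they
accumulate on a compact connected subset of a single component of $P_{E_*}$. We
call this component a \emph{node}. Arcs and nodes form a graph, on which $E$ is
a continuous function, strictly monotone on each arc.

The limit set of an arc is not a single orbit, because a 2-cycle in a tube
around a closed curve cannot separate $g$. So in two converging families we can
always choose loops whose limits have different images. Consequently
\begin{equation}
\label{loccon}
\lk(Z,Z')\ \text{ is locally constant on pairs of points of the graph with the
same } E\ .
\end{equation}
For the same reason, $\lk(Z,hZ)$ is locally constant for each $h\in G$, and so
is $\nu(Z)$. In particular the nodes are compact families, and $s$, $\nu$,
$\mathcal G$ are constant on each connected component of the graph.

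Since $E_0\notin\Xi_N$, the nodes over $E_0$ are exactly the admissible
families of that level, and each is the end of exactly one arc. They include
the members of $\mathcal S$. Let $\mathcal K$ be the connected component of the
graph through some $Z_0\in\mathcal S$. By Proposition~\ref{apriori} and
continuity, the period is less than $N$ on all of $\mathcal K$.

\begin{lemma}
\label{even}
A node of $\mathcal K$ over $(E_0,E_1)$ is the end of an even number of arcs.
\end{lemma}
\begin{proof}
Let $Z_*$ be such a node, with energy $E_*$. It is a compact component of
$P_{E_*}$. So it has a compact subanalytic neighbourhood, on which $\tau<N$,
which meets $P_{E_*}$ only in $Z_*$, and whose boundary misses $P_E$ for
$|E-E_*|\le\delta$. We take $\delta$ so small that this interval contains no
other point of $\Xi_N$.

Triangulate the part of $P$ lying in this neighbourhood and over this interval.
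By (B), the boundary mod $2$ of the sum of its 3-simplices lies over
$E_*\pm\delta$. By triviality, this boundary is the sum of the families found
there. So an even number of these families separate $g$. Each of them continues
to $Z_*$, and so has $s=s(Z_*)\neq0$. They therefore correspond exactly to the
arcs which end at $Z_*$.
\end{proof}

\begin{lemma}
\label{finite}
The graph $\mathcal K$ is finite, and all its nodes over $E_0$ belong to
$\mathcal S$.
\end{lemma}
\begin{proof}
The nodes have finitely many energies. So $E$ attains its maximum on
$\mathcal K$ at some node $Z^*$. Fix a path $\gamma^*$ in $\mathcal K$ from
$Z_0$ to $Z^*$.

Given a node $Z$, take a path from $Z_0$ to $Z^*$ through $Z$. By (D), two
points can move along this path and along $\gamma^*$, starting at $Z_0$ and
keeping equal energies. By (\ref{loccon}), $Z$ has the non-zero linking number
$s(Z_0)$ with some family on $\gamma^*$. So all the nodes lie in a bounded part
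of the universal cover. As there are finitely many nodes and arcs modulo $G$,
the graph $\mathcal K$ is finite.

If $Z$ lies over $E_0$, apply (D) to $\gamma^*$ and to a path from $Z$ to
$Z^*$. The two points start at $Z_0$ and $Z$, and they meet at $Z^*$. Hence
$\lk(Z_0,Z)=s(Z^*)=s(Z_0)$. Also $s(Z)=s(Z_0)$, so $Z\in\mathcal S$ by
Proposition~\ref{odd}(ii).
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{general}}
The set $\mathcal S$ has an odd number of elements. So we can choose
$\mathcal K$ containing an odd number of them. By Lemma~\ref{finite},
$\mathcal K$ is a finite graph with an odd number of nodes over $E_0$, each of
valence one. By Lemma~\ref{even}, its nodes over $(E_0,E_1)$ have even valence.
Therefore $\mathcal K$ has a node $Z_1$ over $E_1$.

By (H2), some orbit in $Y_{E_1}$ is a $g$-line. It is unbounded, so it misses
the compact invariant set $Z_1$. For $E$ close to $E_1$, a nearby $g$-line in
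$Y_E$ then misses the families of an arc ending at $Z_1$. But these families
separate $g$.

This contradiction proves Theorem~\ref{general}. By Lemma~\ref{regularise},
Theorem~\ref{main} follows. \hfill$\square$

\appendix
\section{Existence of a holomorphic disc}
\label{app:disc}
We prove Lemma~\ref{disc}. We use the perturbed Cauchy--Riemann equation of
\cite{Gr,Ch}, in the form given in \cite{Oh}, with its standard transversality
and compactness theory. The additional point is to force a bubble through a
prescribed line.

\medskip\noindent{\bf The line.}
Choose a loop in the interior of $D_E$, in the class $g$, and a unit covector
field along it, both continuous in $E$. Let $\ell$ be the $g$-invariant lift of
the loop to the zero section of $T^*\widetilde\Sigma$. Let $\Pi$ be the
half-plane with boundary $\ell$ swept by the non-negative multiples of the
covector field. The distance from $\ell$ to $Y_E$ has a uniform positive lower
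bound, and $\Pi$ cuts $Y_E$ transversely along a $g$-line. So, for $\delta_2$
small, $L$ stays at a definite distance from $\ell$, and its intersection
number with $\Pi$ is odd.

\medskip\noindent{\bf The displacement.}
Since $\Sigma$ is not compact, it carries a function with no critical points
near the sets $D_E$. The Hamiltonian flow of a large multiple of this function
translates the momenta, and displaces a fixed neighbourhood of all the $M_E$
from itself. After lifting and cutting off, we get a compactly supported
Hamiltonian $\mathcal H$ on $T^*\widetilde\Sigma$ whose time-one map displaces
$L$. Its oscillation is bounded by a constant $C$ independent of $L$.

\medskip\noindent{\bf The discs.}
Lift from $T^*\Sigma$ a geometrically bounded compatible almost complex
structure. Perturb it slightly, on a compact set, to a structure $\mathcal J$
for which all the simple discs with boundary on $L$ are regular. A simple disc
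of Maslov index $m$ then moves in a family of dimension $m-1$. As $L$ is
orientable, $m$ is even, so $m\ge2$. By Lazzarini's theorem \cite{La}, the
class of a non-constant disc is a sum of classes of simple discs with positive
multiplicities. So every non-constant disc has Maslov index at least $2$.

There are no holomorphic spheres, since the symplectic form is exact. By the
monotonicity lemma \cite{Si}, a disc with boundary on $L$ which meets $\ell$
has area at least a uniform constant $c_2>0$. By the same lemma, all the curves
considered below stay in a compact set.

\medskip\noindent{\bf The moduli space.}
For $\lambda\ge0$, let $b_\lambda:\R\to[0,1]$ be a smooth family of compactly
supported cut-offs, first increasing and then decreasing. We take $b_0=0$, and
$b_\lambda=1$ on $[-\lambda,\lambda]$ for $\lambda\ge1$. Consider the finite
energy solutions $u:\R\times[0,1]\to T^*\widetilde\Sigma$ of
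\[
\partial_su+\mathcal J\big(\partial_tu-b_\lambda(s)X_{\mathcal H}(u)\big)=0\,,
\qquad u(\R\times\{0,1\})\subset L\ .
\]
They extend to maps of the closed disc. Let $\mathcal M(B)$ be the space of
pairs $(\lambda,u)$ with $u$ in the relative class $B$. After a small generic
perturbation of the Hamiltonian term for $\lambda>0$, it is a manifold of
dimension $3+m(B)$.

The solutions in $\mathcal M(0)$ have energy at most $C_2=C+1$. There are none
for large $\lambda$, because $L$ is displaced. The boundary of $\mathcal M(0)$
consists of the constant maps at $\lambda=0$, and is a copy of $L$. A sequence
in $\mathcal M(0)$ without convergent subsequences has a Gromov limit. This
limit consists of non-constant $\mathcal J$-holomorphic discs, of total class
$B$ and total area at most $C_2$, and of a principal component in
$\mathcal M(-B)$. Here $m(B)\ge2$.

\medskip\noindent{\bf The count.}
Let $z_r$, $0\le r\le1$, be a radius of the disc, from the centre $z_0$ to a
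boundary point $z_1$. Perturb $\Pi$ and $\ell$ slightly, so that they are in
general position with respect to $L$ and to the evaluation maps of all the
spaces $\mathcal M(B)$. Then
\begin{align*}
\mathcal N_1&=\{(\lambda,u)\in\mathcal M(0):\ u(z_0)\in\Pi\}\,,\\
\mathcal N_2&=\{(\lambda,u,r)\in\mathcal M(0)\times[0,1):\ u(z_r)\in\ell\}
\end{align*}
are one-dimensional manifolds. Glue them along their common boundary
$\{u(z_0)\in\ell\}$. The boundary of the result is $L\cap\Pi$, which has an odd
number of points. So the result is not compact.

Take a sequence in it with no convergent subsequence. Suppose that the marked
point stays in the interior of the disc. Then there is bubbling, which occurs
only at the boundary, and the principal component still satisfies the incidence
condition. It would belong to a manifold of dimension $1-m(B)<0$, which is
impossible.

Hence the sequence lies in $\mathcal N_2$ and $r\to1$. The principal component
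sends $z_1$ into $L$, which is far from $\ell$. So one of the bubbles meets
$\ell$. Since $\mathcal M(-B)$ is not empty, $m(B)\le3$. Thus there is exactly
one bubble, and it has Maslov index $2$. Its area lies in $[c_2,C_2]$, and its
boundary is the required class. \hfill$\square$

\end{document}
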